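\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\uu}{\mathbf u}
\newcommand{\vom}{\boldsymbol\omega}
\newcommand{\jX}{\langle X\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fL}{\mathfrak L}
\let\na\nabla \let\pa\partial \let\om\omega \let\th\theta \let\Om\Omega
\let\lam\lambda \let\les\lesssim \let\e\varepsilon \let\kp\kappa

\title[Blowup with polynomial data]{Nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with polynomial data in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

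\begin{abstract}
We prove that there is a polynomial velocity field in the unit ball whose solution to the 3D incompressible Euler equations blows up in finite time. More generally, blowup occurs from a polynomial initial vorticity in every smooth bounded axisymmetric domain, and for the 2D Boussinesq equations in every smooth bounded planar domain. After rescaling, these solutions converge exponentially fast to a smooth recurrent solution close to the approximate profile of Chen and Hou. This gives the exact blowup rates, the singular set, and the critical H\"older exponent. The blowup is stable in finite codimension, with no condition on reflection symmetry or support. The proof starts from the computer-assisted estimates of Chen and Hou and needs no further computation. We do not prove that the limiting solution is stationary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

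\section{Introduction}

Let $\uu$ be the velocity of an ideal incompressible fluid in a domain $\cD\subset\R^3$, tangent to $\pa\cD$. The vorticity $\vom=\na\times\uu$ solves the Euler equations
\[
\vom_t+\uu\cdot\na\vom=\vom\cdot\na\uu .
\]
Whether the stretching term on the right can produce a singularity from regular data is a classical question. Guided by the computation of Luo and Hou \cite{LH}, Chen and Hou \cite{CH1,CH2} proved nearly self-similar blowup from smooth data, for the 2D Boussinesq equations in the half plane and for the axisymmetric Euler equations in a periodic cylinder. Their solutions have a reflection symmetry. In the Euler case the data must vanish near the axis, so they cannot be real analytic. The rescaled solution stays near an approximate profile in a weighted $C^{1/2}$ norm, and its long time behavior is left open.

In this paper we remove the restrictions on the domain, the reflection symmetry and the support, and we construct solutions whose asymptotics can be described. The two theorems below are consequences of the more precise Theorem~\ref{thm:main}. In both, $\gamma$ is a fixed number with $|\gamma-2.92|<0.01$, and $n\geq1$ is any prescribed integer.

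\begin{thm}\label{thm:B}
Let $\cD\subset\R^2$ be a smooth bounded domain. There are initial data with polynomial vorticity and density whose solution to the 2D Boussinesq equations blows up at a finite time $T$. As $t\to T$,
\[
\|\om(t)\|_{L^\infty}\asymp (T-t)^{-1},\qquad \|\na\th(t)\|_{L^\infty}\asymp (T-t)^{-2}.
\]
The solution stays bounded in $C^n$ away from one boundary point. If $\cD$ is a disk, the initial velocity is a polynomial as well.
\end{thm}

\begin{thm}\label{thm:E}
Let $\cD\subset\R^3$ be a smooth bounded axisymmetric domain. There is an axisymmetric initial velocity with polynomial vorticity whose solution to the 3D Euler equations blows up at a finite time $T$. As $t\to T$, the angular and the full vorticity satisfy
\[
\|\om^\vartheta(t)\|_{L^\infty}\asymp (T-t)^{-1},\qquad \|\vom(t)\|_{L^\infty}\asymp (T-t)^{-2}.
\]
The velocity stays bounded in $C^n$ away from one circle on $\pa\cD$. It stays bounded in $C^\alpha(\cD)$ for $\alpha<1-2/\gamma\approx0.315$, and not for $\alpha>1-2/\gamma$. If $\cD$ is a ball, the initial velocity is a polynomial vector field. The result also holds in the periodic cylinder, with trigonometric polynomials in the axial variable.
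\end{thm}

We now describe the main idea. To transplant a blowup solution to a new domain, one usually linearizes around an exact self-similar profile and removes finitely many unstable modes. No exact profile is known here, so there is no spectrum to work with. The toy model
\[
w'=a(\tau)w+w^2+\delta e^{-\tau}
\]
shows what is needed instead. If $a$ has a long time average, one gets a small decaying solution by integrating forward when the average is negative, and backward from $\tau=\infty$ otherwise. For a general bounded $a$ both procedures can fail. We therefore need a reference solution along which all relevant averages exist.

To find it, we first show that the Chen--Hou solution is bounded in weighted Sobolev spaces of every order, uniformly in time. Its limit set is then compact and carries an ergodic measure, and we take a typical point as the reference solution. The linearized flow is a contraction up to a compact error. The multiplicative ergodic theorem thus supplies a finite dimensional space of slow modes, which we remove by Brouwer's theorem. This last step tolerates small changes in the data, and that is how we reach polynomials.

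There has been rapid progress on singularities of ideal fluids. Elgindi \cite{E} constructed self-similar blowup with $C^{1,\alpha}$ velocity. See \cite{CH0,EP} for related results, and \cite{Sh,C,SWZZ} for the full range $\alpha<1/3$ without swirl. The multiscale method of C\'ordoba and Mart\'inez-Zoroa \cite{CM} led to blowup with smooth forcing \cite{AB}. It then led to unforced blowup from $C^\infty$ data without boundary, for the Euler equations on $\R^3$ \cite{O} and $\mathbb T^3$ \cite{ABC}, for axisymmetric flows \cite{SWZ} (see also \cite{Int}), and for the Boussinesq equations \cite{CHX}. These data are built from infinitely many localized oscillations. To our knowledge, blowup of finite energy Euler flows from real analytic data was not known in any smooth domain.

Several of our tools are borrowed. Coercivity up to a compact operator, followed by a topological argument, is used around exact profiles in \cite{MRRS,BCG,EP,SWZZ}. Obtaining damping from weights adapted to an outgoing flow is a central idea of \cite{CH1}; see also \cite{CCSV}. The comparison of Euler with Boussinesq near a wall follows \cite{CH0,CH1}. Stable manifolds of typical orbits in infinite dimensions go back to Ruelle \cite{R}.

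Section~\ref{sec:frame} recalls what we use from \cite{CH1,CH2} and states the main theorem. Section~\ref{sec:high} proves the higher order bounds, and Section~\ref{sec:lin} constructs the reference solution. Section~\ref{sec:err} estimates the error caused by the geometry. Section~\ref{sec:blow} completes the proof. Some technical estimates are placed in the appendices.

\section{The analytic framework and the main result}\label{sec:frame}

\subsection{Dynamic rescaling formulation}
Write $X=(x,y)\in\R^2_+=\{y>0\}$ and $\jX=(1+|X|^2)^{1/2}$. Let $B_\rho$ be the half disk of radius $\rho$ centered at $0$. The rescaled Boussinesq equations for $W=(\om,\th)$ are
\begin{equation}\label{eq:res}
\om_\tau+V\cdot\na\om=c_\om\om+\th_x,\qquad \th_\tau+V\cdot\na\th=c_\th\th,\qquad V=c_lX+u[\om],
\end{equation}
with $c_\th=c_l+2c_\om$. Here $u[\om]=(u_1,u_2)=\na^\perp\phi=(-\phi_y,\phi_x)$, where
\[
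-\Delta\phi=\om,\qquad \phi(x,0)=0,\qquad \na\phi(0)=0,\qquad \na^2\phi\in L^8 .
\]
If $\om$ is odd in $x$, this is the usual Biot--Savart law. We use the following facts about the computer-assisted construction of Chen and Hou.

\begin{prop}[Chen--Hou \cite{CH1,CH2}]\label{prop:CH}
There are an approximate steady state $(\bar\om,\bar\th,\bar c_l,\bar c_\om)$, with velocity $\bar u=u[\bar\om]$, and a global smooth solution of \eqref{eq:res} with data in $C_c^\infty(\overline{\R^2_+})$, such that the following hold uniformly in $\tau\geq0$.
\begin{enumerate}
\item[(a)] $\om,\bar\om$ are odd and $\th$ is even in $x$, and $\th(0,y)=0$. The numbers $\om_x(0)$ and $\th_{xx}(0)$ are nonzero constants. Moreover $c_l=\bar c_l\approx3.0065$, $\bar c_\om\approx-1.0294$, $c_\om=c_l/2+\pa_xu_1(0)$, and
\[
|c_\om-\bar c_\om|,\ |\pa_x(u_1-\bar u_1)(0)|<5\cdot10^{-4}.
\]
\item[(b)] $\bar c_lx+\bar u_1\geq0.4x$ and $\bar c_ly+\bar u_2\geq0.4y$ for $x,y\geq0$.
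\item[(c)] $|\om-\bar\om|\leq\min(10^{-3},\,10^{400}|X|,\,|X|^{-1/16})$.
\item[(d)] $|\om|\les\jX^{-1/16}$ and $|\na\th|\les1$. The $C^{1/2}$ norm of $(\om,\na\th)$ on $\{Y\in\R^2_+:|Y-X|<1\}$ is $O(\jX)$.
\end{enumerate}
\end{prop}

We indicate where these facts are found. Part (a) and the first bound in (c) are \cite[Theorem 3 and Section 2.1]{CH2}, with the exponents given in \cite[Section 2.4]{CH1}. Part (b) is the outgoing property stated in \cite[Section 2.4]{CH1}, where the constants are about $0.47$ and $3$.

The remaining bounds are much weakened forms of the energy bound $E_4<E_*=5\cdot10^{-6}$ in \cite[Lemmas 2.4, 2.5]{CH2}. There the perturbation is written as $W_1+\widehat W_2$. The energy controls weighted $L^\infty$ and $C^{1/2}$ norms of $W_1$, with the weights of \cite[Appendix A.1]{CH2}. In particular, the vorticity of $W_1$ is at most $E_*|X|^{2.9}$ and at most $100E_*|X|^{-1/16}$. The part $\widehat W_2$ is supported in the computational domain, which has size about $10^{15}$. Its $C^2$ norm is bounded in \cite[Section 3]{CH2} by quantities computed in floating point interval arithmetic. The constant $10^{400}$ in (c) exceeds every double precision number, so the computed values play no role.

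By (a), throughout the paper
\begin{equation}\label{eq:range}
3\leq c_l\leq3.01,\qquad -1.04\leq c_\om(\tau)\leq-1.02 .
\end{equation}

\subsection{The equations in a general domain}
We treat both systems at once, using a parameter $\kp\in\{0,1\}$.

For the axisymmetric Euler equations set $\kp=1$, $U=(u^r,u^z)$, $\Om=\om^\vartheta/r$ and $H=(u^\vartheta/r)^2$. Following \cite{HL}, regard $r$ as the radius in $\R^4$. Then $\cD$ lifts to a smooth five dimensional domain $D$, on whose closure $\Om$ and $H$ are smooth.

For the Boussinesq equations $\uu_t+\uu\cdot\na\uu+\na p=-\th e_2$, $\th_t+\uu\cdot\na\th=0$, set $\kp=0$, $D=\cD$, $(z,r)=(x_1,1-x_2)$, $U=\uu$, $H=\th$ and $\Om=\pa_zU^r-\pa_rU^z$.

In both cases
\begin{equation}\label{eq:phys}
\begin{gathered}
\Om_t+U\cdot\na\Om=H_z,\qquad H_t+U\cdot\na H=4\kp\psi_zH,\\
-(\pa_r^2+3\kp r^{-1}\pa_r+\pa_z^2)\psi=\Om,\qquad (U^r,U^z)=(-r^\kp\psi_z,\ 2\kp\psi+r^\kp\psi_r),
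\end{gathered}
\end{equation}
and $\Theta=r^{4\kp}H-1$ is transported by $U$.

The function $r^{2\kp}\psi$ is the flux function of $U$, where $U$ is extended by zero outside $\cD$. It vanishes on the outer boundary, and on the axis if $\kp=1$. On each other boundary component it is a constant of size $O(\|\uu\|_{L^2})$. Hence
\begin{equation}\label{eq:glob}
\|\psi\|_{W^{2,s}(D)}\les_s\|\Om\|_{L^s(D)}+\|\uu\|_{L^2},\qquad 1<s<\infty .
\end{equation}

A \emph{datum} is a pair $(\Om,H)$ of functions of $(r,z)$ that are smooth on $\overline D$, with $H>0$. It determines the initial velocity through $\psi|_{\pa D}=0$ and, if $\kp=1$, $u^\vartheta=r\sqrt H$. In the periodic cylinder the condition $\psi|_{\pa D}=0$ persists, because the axial momentum is conserved.

We use the classical local theory \cite{BB,T,F}, which applies to both systems. Each datum has a unique maximal smooth solution. It depends continuously on the datum in $C^\infty$ on compact time intervals, and it continues as long as $\na\uu$ and $\na H$ are bounded.

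Let $P$ be a boundary point at which $r$ is maximal. After a translation and a dilation, $P$ is $(r,z)=(1,0)$. Near $P$ the domain is $\{r<h(z)\}$, with $h(0)=1$ and $h'(0)=0$. Given the axial position $q(t)$ of a fluid particle on the boundary near $P$, we use the flat coordinates
\begin{equation}\label{eq:flat}
x=z-q(t),\qquad y=h(z)-r .
\end{equation}
Given $c_\om(\tau)$ and $\ell_0\in(0,1)$, define
\begin{equation}\label{eq:scales}
\ell(\tau)=\ell_0e^{-c_l\tau},\quad \lam(\tau)=\ell_0^{1/3}\exp\int_0^\tau c_\om,\quad t(\tau)=\int_0^\tau\lam,\quad T=t(\infty).
\end{equation}
By \eqref{eq:range}, $\lam\asymp T-t$ and $\ell^{0.35}\leq\lam\leq\ell^{1/3}$.

\begin{thm}\label{thm:main}
There is a solution $W^*=(\om^*,\th^*)$ of \eqref{eq:res}, defined for all $\tau\in\R$ and smooth in $X$, which is a uniformly recurrent limit of time translates of the solution in Proposition~\ref{prop:CH}. For this solution the limit
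\[
\gamma=\lim_{\tau\to\infty}\frac{\log\ell(\tau)}{\log (T-t(\tau))}
\]
exists, and $|\gamma-2.92|<0.01$.

Let $\cD$ be as in Theorem~\ref{thm:B} or \ref{thm:E}, and let $n\geq1$. There are a closed finite dimensional ball $\cB$, a continuous family of data $(\Om_\xi,H_\xi)_{\xi\in\cB}$, an integer $n'$, and numbers $\ell_0,\mu,\e'>0$ with the following property. Every family of data that is continuous from $\cB$ to $C^\infty$, and is within $\e'$ of this family in $C^{n'}$, contains a datum whose solution blows up at time $T$ and satisfies:
\begin{enumerate}
\item[(i)] For some boundary particle with $q(t)\to0$, every $R>0$, and all large $\tau$,
\[
\big\|(\lam\Om,\ \lam^2\ell^{-1}\Theta)(\ell\,\cdot\,,t(\tau))-W^*(\tau)\big\|_{C^n(B_R)}\leq C_Re^{-\mu\tau}.
\]
\item[(ii)] As $t\to T$, $\|\Om\|_{L^\infty}\asymp(T-t)^{-1}$, $\|\na H\|_{L^\infty}\asymp(T-t)^{-2}$, and $H\asymp1$.
\item[(iii)] $\Om,H,U$ stay bounded in $C^n$ outside any neighborhood of $P$ in the $(r,z)$ plane.
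\item[(iv)] $U$ stays bounded in $C^\alpha$ for $\alpha<1-1/\gamma$. The function $H$ stays bounded in $C^\alpha$ for $\alpha<1-2/\gamma$, and is unbounded in $C^\alpha$ for $\alpha>1-2/\gamma$.
\end{enumerate}
\end{thm}

In particular, any small smooth perturbation of the data can be compensated by adjusting the finitely many parameters $\xi$. This is what we mean by stability in finite codimension.

\medskip\noindent\textbf{Nearly self-similar and asymptotically self-similar blowup.}
One would like $W^*$ to be independent of $\tau$, and the set of blowup data to be open. We prove neither. If the limit set $\fL$ of Section~\ref{sec:lin} contains a steady state, our proof applies with that state as $W^*$, and (i) is then asymptotically self-similar blowup. The existence of such an exact profile remains open.

\subsection{The main steps in the proof of Theorem~\ref{thm:main}}
Let $\|\cdot\|$ denote the norm of $L^8(\R^2_+)$. For $w=(\om,\th)$ define
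\begin{gather*}
\|f\|_{n,\sigma}=\sum_{j\leq n}\|\jX^{j-\sigma}\na^jf\|,\\
\|w\|_k=\|\om\|_{k,0}+\|\th\|_{k+1,2/3},\qquad |w|_*=\|\om\|+\|\jX^{-2/3}\th\| .
\end{gather*}
Let $\cX^k=\{w:\|w\|_k<\infty\}$, with no symmetry imposed. It is separable and reflexive, and $C_c^\infty(\overline{\R^2_+})$ is dense in it. The inequalities we need for these norms are in Appendix~\ref{app:ineq}. The first step, proved in Appendix~\ref{app:out}, passes from the approximate profile to the true solution.

\begin{lem}\label{lem:out}
The solution in Proposition~\ref{prop:CH} satisfies $X\cdot V\geq|X|^2/20$ and $\sup_\tau|W|_*<\infty$. The triple $(\om,\jX^{1/3}\na\th,\na u)$ stays in a compact subset $\mathcal K$ of $C_0(\overline{\R^2_+})$, the space of continuous functions vanishing at infinity.
\end{lem}

The second step upgrades the $C^{1/2}$ bounds to bounds of all orders.

\begin{lem}\label{lem:high}
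The same solution satisfies $\sup_{\tau\geq0}\|W(\tau)\|_k<\infty$ for every $k$.
\end{lem}

The third step replaces spectral theory. Let $\Phi(\tau,s)$ be the solution operator of the linearization of \eqref{eq:res} around $W^*$, with $c_l$ and $c_\om(\tau)$ held fixed.

\begin{lem}\label{lem:dich}
There is $W^*$ as in the first paragraph of Theorem~\ref{thm:main} with the following property. For every $k\geq100$ there are $\mu\in(0,1/10)$ and a finite rank projection $\Pi$ on $\cX^k$ such that $\Pi(s)=\Phi(s,0)\Pi\,\Phi(0,s)$ satisfies
\begin{equation}\label{eq:dich}
\begin{aligned}
\|\Phi(\tau,s)(I-\Pi(s))\|_{\cX^k\to\cX^k}&\leq Ce^{3\mu s/2-\mu\tau},&& \tau\geq s\geq0,\\
\|\Phi(\tau,s)\Pi(s)\|_{\cX^k\to\cX^k}&\leq Ce^{3\mu s/2-\mu\tau},&& s\geq\tau\geq0 .
\end{aligned}
\end{equation}
\end{lem}

The fourth step, Lemma~\ref{lem:err}, shows that a localized solution of \eqref{eq:phys} solves \eqref{eq:res} up to an error $O(\ell^{1/8})$. The last step is the fixed point argument of Section~\ref{sec:blow}.

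\section{Estimate the higher order derivatives}\label{sec:high}

In this section $W^*$ is any solution of \eqref{eq:res} that satisfies \eqref{eq:range}, $\na\th^*(0)=0$, and the conclusions of Lemma~\ref{lem:out} with the same set $\mathcal K$. We write $V^*$ for its transport field. The constants do not depend on the choice of $W^*$.

\subsection{Damping at the top order}
For a tensor $Z$ of order $n$, put
\[
(\na V\star Z)_{i_1\dots i_n}=\sum_{m,j}\pa_{i_m}V^j\,Z_{i_1\dots i_{m-1}\,j\,i_{m+1}\dots i_n}.
\]
Then $Z\cdot(\na V\star Z)\geq n\Lambda|Z|^2$, where $\Lambda$ is the least eigenvalue of the symmetric part of $\na V$. Given $w=(\om,\th)$ and a vector field $v$ tangent to the boundary, let $D_\tau=\pa_\tau+(V^*+v)\cdot\na$ and define
\begin{align*}
R_1&=(D_\tau-c_\om)\na^k\om+\na V^*\star\na^k\om-\na^k\th_x,\\
R_2&=(D_\tau-c_\th)\na^{k+1}\th+\na V^*\star\na^{k+1}\th+(\na^{k+1}u[\om])\cdot\na\th^* .
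\end{align*}
We write $|R|_k=\|\jX^kR_1\|+\|\jX^{k+1/3}R_2\|$.

\begin{lem}\label{lem:top}
Let $k\geq100$. There is a smooth radial function $\zeta$, constant for large $|X|$, such that
\[
Z_1=e^{-\zeta}\jX^k\na^k\om,\qquad Z_2=e^{-\zeta}\jX^{k+1/3}\na^{k+1}\th,\qquad [w]_k=(\|Z_1\|^8+\|Z_2\|^8)^{1/8}
\]
satisfy
\begin{equation}\label{eq:top}
\frac d{d\tau}[w]_k\leq-\frac14[w]_k+C\big(\|w\|_{k-1}+\|v\|_{2,5/4}[w]_k+|R|_k\big).
\end{equation}
\end{lem}

\begin{proof}
Put $b=\jX^{1/3}|\na\th^*|$ and $Y=e^{-\zeta}\jX^k\na^{k+1}u[\om]$. We differentiate $[w]_k^8$ and integrate the transport terms by parts. There is no boundary term, and $\operatorname{div}V^*=2c_l$. By \eqref{eq:sob}, $|\na v|+|v|/\jX\les\|v\|_{2,5/4}$. Therefore
\begin{multline*}
\frac18\frac d{d\tau}[w]_k^8\leq\sum_{i=1,2}\int(d_i-V^*\cdot\na\zeta)|Z_i|^8+\int\jX^{-1/3}|Z_1|^7|Z_2|\\
+\int b|Z_2|^7|Y|+C[w]_k^7\big(\|v\|_{2,5/4}[w]_k+|R|_k\big),
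\end{multline*}
where
\[
d_1=c_\om+\frac{c_l}4+k\frac{X\cdot V^*}{\jX^2}-k\Lambda,\qquad
d_2=c_\th+\frac{c_l}4+\Big(k+\frac13\Big)\frac{X\cdot V^*}{\jX^2}-(k+1)\Lambda .
\]

Apply \eqref{eq:elltop} to $e^{-\zeta}\phi$, where $\phi$ is the stream function of $\om$. The terms in which a derivative falls on $e^{-\zeta}$ contain at most $k+1$ derivatives of $\phi$. By \eqref{eq:ell},
\[
\|Y\|\leq C_k\|Z_1\|+C_{k,\zeta}\|w\|_{k-1}.
\]
The point is that $C_k$ does not depend on $\zeta$. The H\"older and Young inequalities give
\[
\int b|Z_2|^7|Y|\leq10^{-3}\|Z_1\|^8+C_k'\int b^{8/7}|Z_2|^8+C_{k,\zeta}[w]_k^7\|w\|_{k-1}.
\]
It thus suffices to arrange $\tilde d_i-V^*\cdot\na\zeta\leq-1/4$, where
\[
\tilde d_1=d_1+\jX^{-1/3}+10^{-3},\qquad \tilde d_2=d_2+\jX^{-1/3}+C_k'b^{8/7}.
\]
These functions are bounded and do not depend on $\zeta$.

As $|X|\to\infty$, both $\Lambda$ and $X\cdot V^*/\jX^2$ tend to $c_l$, and $b\to0$. Hence $\tilde d_1\to c_\om+c_l/4+10^{-3}$ and $\tilde d_2\to2c_\om+7c_l/12$. Both limits are below $-0.26$ by \eqref{eq:range}. At $X=0$ we have $b=0$ and $\Lambda\geq1/20$, so $\tilde d_i\leq3-k/20\leq-2$.

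Since $\mathcal K$ is compact, there are $0<\rho_1<\rho_2$, independent of $\tau$, with $\tilde d_i\leq-1/4$ for $|X|\leq\rho_1$ and for $|X|\geq\rho_2$. Take $\zeta$ nondecreasing in $|X|$ with a large slope on $[\rho_1,\rho_2]$. Because $X\cdot V^*\geq|X|^2/20$, the required inequality holds everywhere.
\end{proof}

By \eqref{eq:int}, for every $\epsilon>0$,
\begin{equation}\label{eq:equiv}
\|w\|_k\asymp[w]_k+|w|_*,\qquad \|w\|_{k-1}\leq\epsilon[w]_k+C_\epsilon|w|_* .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:high}}
The solution $W$ is smooth and compactly supported at each time. Apply Lemma~\ref{lem:top} with $w=W^*=W$ and $v=0$. By the Leibniz rule, $R_1$ and $R_2$ are sums of terms
\[
\na^jf\,\na^{k-j}g,\qquad 1\leq j\leq k-1 .
\]
Here $f=\na u$. For $R_1$ we have $g=\om$ and set $\sigma=0$. For $R_2$ we have $g=\na\th$ and set $\sigma=1/3$.

Fix $\epsilon>0$. Since $\mathcal K$ is compact, at each time we can write $f=f'+f''$ and $g=g'+g''$, where $f',g'$ belong to a fixed finite subset of $C_c^\infty$ and $\|f''\|_{L^\infty},\|\jX^\sigma g''\|_{L^\infty}\leq\epsilon$. Since $1\leq j\leq k-1$, the terms containing $f'$ or $g'$ contribute at most $C_\epsilon(\|W\|_{k-1}+1)$ to $|R|_k$. By \eqref{eq:moser} and \eqref{eq:ell}, the term containing $f''$ and $g''$ contributes at most $C\epsilon\|W\|_k+C_\epsilon$.

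Choose $\epsilon$ small and use \eqref{eq:equiv} together with the bound on $|W|_*$. This gives $\frac d{d\tau}[W]_k\leq-\frac18[W]_k+C$, which proves the lemma. \qed

\section{Construct the limiting solution and estimate the linearized equations}\label{sec:lin}

\subsection{The limit set}
Let $\fL$ be the set of limits of $W(\cdot+\tau_j)$ as $\tau_j\to\infty$. The convergence is in $C^\infty_{\rm loc}(\overline{\R^2_+})$, locally uniformly in time. By Lemma~\ref{lem:high} and the equation, $\fL$ is a nonempty compact metric space.

The velocities converge locally by \eqref{eq:ell}, and so does $c_\om=c_l/2+\pa_xu_1(0)$. Hence each $W^*\in\fL$ solves \eqref{eq:res} for all $\tau\in\R$. It inherits Proposition~\ref{prop:CH}(a) and Lemmas~\ref{lem:out} and \ref{lem:high}. By \eqref{eq:sob}, uniformly on $\fL$,
\begin{equation}\label{eq:point}
|\na^j\om^*|\les\jX^{-1/4-j},\qquad |\na^j\th^*|\les\jX^{5/12-j},\qquad |\na^ju[\om^*]|\les\jX^{3/4-j}.
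\end{equation}

The shift $\mathsf TW^*=W^*(\cdot+1)$ is a homeomorphism of $\fL$. Fix a minimal closed invariant set $\fL_0\subset\fL$, and an ergodic invariant probability measure on it. Every point of $\fL_0$ is uniformly recurrent.

By Birkhoff's theorem, $\tau^{-1}\int_0^\tau c_\om$ converges to a constant $\langle c_\om\rangle$ for almost every $W^*$. Thus $\gamma=-c_l/\langle c_\om\rangle$ exists, and Proposition~\ref{prop:CH}(a) gives $|\gamma-2.92|<0.01$.

\subsection{Contraction up to a compact error}
For $W^*\in\fL$ the linearized equations are $w_\tau=\cL w$, where
\[
\cL w=-V^*\cdot\na w+(c_\om\om+\th_x,\ c_\th\th)-u[\om]\cdot\na W^* .
\]
The field $V^*$ is tangent to the boundary and satisfies $|\na^jV^*|\les\jX^{1-j}$. Its flow therefore acts boundedly on $\cX^k$ in both time directions. The other terms of $\cL$ are bounded on $\cX^k$ by \eqref{eq:point} and \eqref{eq:ell}. Hence $\Phi(\tau,s)$ is defined for all $\tau,s$, with norm at most $Ce^{C|\tau-s|}$.

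For a solution of $w_\tau=\cL w$ and $v=0$, the remainders $R_i$ contain at most $k-1$ derivatives of $\om$ and at most $k$ derivatives of $\th$ and $u[\om]$. So \eqref{eq:point} and \eqref{eq:ell} give
\begin{equation}\label{eq:Rlin}
|R|_k\les\|w\|_{k-1}.
\end{equation}

Next we estimate $|w|_*$. In the $L^8$ estimate of $\om$ the local coefficient is $c_\om+c_l/4\leq-0.26$. For $\jX^{-2/3}\th$ it is $c_\th+c_l/4-\frac23X\cdot V^*/\jX^2$, which is at most $-0.26$ for large $|X|$. By \eqref{eq:point}, for large $\rho$ the coupling terms
\[
\th_x,\qquad u[\om]\cdot\na\om^*,\qquad \jX^{-2/3}u[\om]\cdot\na\th^*
\]
have $L^8$ norm at most $C\rho^{-1/4}\|w\|_0$ outside $B_\rho$. Therefore
\begin{gather*}
\frac d{d\tau}|w|_*\leq-0.26|w|_*+C\rho^{-1/4}\|w\|_0+C_\rho Q(w),\\
Q(w)=\|\th\|_{W^{1,8}(B_\rho)}+\|u[\om]\|_{L^8(B_\rho)} .
\end{gather*}

Combine this with \eqref{eq:top}, \eqref{eq:Rlin} and \eqref{eq:equiv}. Choosing first $\epsilon$ small, then $\nu$ small, and then $\rho$ large, we find that the equivalent norm $E(w)=\nu[w]_k+|w|_*$ satisfies
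\begin{equation}\label{eq:LY}
E(\Phi(\tau,0)w)\leq e^{-\tau/5}E(w)+C\int_0^\tau Q(\Phi(s,0)w)\,ds .
\end{equation}
This is obtained first for $w\in\cX^{k+1}$, and then for $w\in\cX^k$ by density.

By Rellich's theorem and dominated convergence, the last integral tends to zero when $w\rightharpoonup0$ in $\cX^k$. Since $\cX^k$ is reflexive, its unit ball is totally bounded for the seminorm defined by this integral. So $\Phi(\tau,0)$ maps the unit $E$-ball into a finite union of $E$-balls of radius $3e^{-\tau/5}$. In other words, the measure of noncompactness of $\Phi(\tau,0)$ has exponential growth rate at most $-1/5$.

\subsection{Proof of Lemma~\ref{lem:dich}}
We use the multiplicative ergodic theorem in the following form \cite[Theorem 4.1]{LL}.

\begin{quote}
Let $A^n_W$, $n\in\mathbb Z$, be a strongly measurable cocycle of invertible operators on a separable Banach space, over an invertible ergodic transformation $\mathsf T$. Assume that $A^{\pm1}_W$ are uniformly bounded. Suppose that the growth rate $\varkappa$ of the measure of noncompactness is less than the top Lyapunov exponent. Then the Lyapunov exponents above $\varkappa$ can accumulate only at $\varkappa$. If $-\mu>\varkappa$ is not an exponent, there is a strongly measurable family of finite rank projections with $A^1_W\Pi_W=\Pi_{\mathsf TW}A^1_W$ such that, almost everywhere,
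\[
M_1(W)=\sup_{n\geq0}e^{\mu n}\|A_W^n(I-\Pi_W)\|<\infty,\qquad M_2(W)=\sup_{n\geq0}e^{-\mu n}\|A_W^{-n}\Pi_W\|<\infty .
\]
Here $\|\cdot\|$ is the operator norm, and $\Pi_W$ projects onto the Oseledets spaces with exponent above $-\mu$.
\end{quote}

We apply this on $\fL_0$, with $A^n=\Phi(n,0)$ acting on $\cX^k$. To check measurability, fix $w$ and let $W_j\to W^*$ in $\fL_0$. The corresponding linearized solutions with datum $w$ are bounded in $\cX^k$ and equicontinuous in time in $\cX^{k-1}$. Any weak limit solves the linearized equations around $W^*$. By uniqueness, $W^*\mapsto\Phi(1,0)w$ is weakly continuous, and hence measurable by Pettis' theorem.

We showed above that $\varkappa\leq-1/5$. The top exponent is positive, because $(0,\exp\int_0^\tau c_\th)$ solves the linearized equations and $c_\th\geq0.9$. Choose $\mu\in(0,1/10)$ so that $-\mu$ is not an exponent.

Since $A^{\pm1}$ are uniformly bounded and intertwine the projections, $\log M_i\circ\mathsf T-\log M_i$ is bounded. By Birkhoff's theorem, $n^{-1}\log M_i(\mathsf T^nW)$ converges almost everywhere. The limit is zero by Poincar\'e recurrence. Thus $M_i(\mathsf T^nW)\leq C(W)e^{\mu n/2}$ for $n\geq0$.

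This is \eqref{eq:dich} at integer times, and the bound for $\Phi$ on unit time intervals extends it to all times. Finally, choose $W^*$ in the intersection over $k$ of these sets of full measure, and such that $\gamma$ exists. \qed

\section{Estimate the error from the geometry}\label{sec:err}

From now on $W^*$ is fixed, $k\geq100$, and $K=k+1$. We use the function $c_\om(\tau)$ of $W^*$ in \eqref{eq:scales}.

\subsection{Inner and outer variables}
Let $\cN_\rho$ be the neighborhood of $P$ given by $z^2+(h(z)-r)^2<\rho^2$. Fix $\delta$ so small that the coordinates \eqref{eq:flat} are valid and $r\geq1/2$ on $\cN_{10\delta}$. We take $\ell_0$ so small that $2\ell_0^{1/8}\leq\delta/10$.

Let $\chi(x,y)$ be a cutoff equal to $1$ on $B_\delta$ and supported in $B_{2\delta}$. Let $\chi_o$ be a fixed smooth function on $\overline D$, equal to $0$ on $\cN_{\delta/2}$ and to $1$ outside $\cN_{3\delta/4}$. For a smooth solution of \eqref{eq:phys} and a boundary particle $q$, define
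\begin{align*}
W(X,\tau)&=(\om,\th)=(\lam\chi\Om,\ \lam^2\ell^{-1}\chi\Theta)(\ell X,t(\tau)),\\
O(\tau)&=\|\chi_o\Om\|_{W^{K,8}(D)}+\|\chi_oH\|_{W^{K+1,8}(D)} .
\end{align*}
The natural sizes of $\Om$ and $\Theta$ will be $S_1=\lam^{-1}\ell^{1/4}$ and $S_2=\lam^{-2}\ell^{7/12}$. Since $\ell^{0.35}\leq\lam\leq\ell^{1/3}$,
\begin{equation}\label{eq:S}
\ell_0^{-1/12}\leq S_1\leq S_2\leq\ell^{-1/8}.
\end{equation}

\begin{lem}\label{lem:err}
Suppose that at time $\tau$,
\[
\|W-W^*\|_K\leq1,\qquad O\leq\ell_0^{-1/12},\qquad |q|\leq2\ell^{1/8},\qquad \|\uu\|_{L^2}\les\ell_0^{-1/12}.
\]
Then
\begin{equation}\label{eq:inner}
W_\tau+(c_lX+u[\om]+e)\cdot\na W=(c_\om\om+\th_x,\ c_\th\th)+\cE,
\end{equation}
where $e$ is tangent to the boundary and, with constants independent of $\ell_0$,
\[
\|e\|_{K+1,5/4}+\|\cE\|_K\les\ell^{1/8},\qquad \Big|\frac{dq}{d\tau}\Big|\les\ell^{1/4},\qquad \frac{dO}{d\tau}\les\ell^{1/12}.
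\]
\end{lem}

The rest of this section proves the lemma. In the flat coordinates put $d=(\ell^2+x^2+y^2)^{1/2}$ and
\[
|g|_{n,\sigma}=\sum_{j\leq n}\|d^{j-\sigma}\na^jg\|_{L^8}.
\]
The norm is taken on $B_{8\delta}$ for $\Om$ and $\Theta$, on $B_{4\delta}$ for the stream function and the velocity, and on $\R^2_+$ for compactly supported functions and their velocities $u[\cdot]$. On $\R^2_+$ we have the scaling relation
\begin{equation}\label{eq:scal}
\|g(\ell\,\cdot)\|_{n,\sigma}=\ell^{\sigma-1/4}|g|_{n,\sigma}.
\end{equation}
At every point $\chi=1$ or $\chi_o=1$. So the hypotheses and \eqref{eq:S} give
\begin{equation}\label{eq:size}
|\Om|_{K,0}\les S_1,\qquad |\Theta|_{K+1,2/3}\les S_2 .
\end{equation}
The same bounds hold for $\Om$ in $W^{K,8}$ and for $H$ in $W^{K+1,8}$ outside $\cN_{\delta/4}$.

We use two simple rules on $B_{8\delta}$.
\begin{enumerate}
\item[(R1)] If $c(r,z)$ is smooth and $c(P)=0$, then $d^j|\na^jc|\les d+|q|\les d^{1/8}$. Hence $|cg|_{n,\sigma+1/8}\les|g|_{n,\sigma}$.
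\item[(R2)] Since $1/d$ is integrable, a function with bounded derivatives has $|\cdot|_{n,1/8}\les1$. If it also vanishes at $(x,y)=0$, then $|\cdot|_{n,9/8}\les1$.
\end{enumerate}

\subsection{The stream function}
By \eqref{eq:glob}, $\|\psi\|_{W^{2,8}(D)}\les S_1$. Since $\dim D<8$, this gives $\|\na\psi\|_{L^\infty}\les S_1$. In particular $|dq/d\tau|\les\lam S_1=\ell^{1/4}$.

Put $\beta=\psi_y(0)$ and $\psi_0=\psi-\beta y$. Then $|\beta|\les S_1$, $\psi_0(x,0)=0$ and $\na\psi_0(0)=0$. In the flat coordinates the elliptic equation reads
\begin{equation}\label{eq:psi0}
-\Delta\psi_0=\Om+2h'\psi_{0,xy}+h'^2\psi_{0,yy}+(h''-3\kp r^{-1})(\psi_{0,y}+\beta).
\end{equation}
Hardy's inequality gives $\|d^{-2}\psi_0\|_{L^8(B_{8\delta})}\les S_1$. Now apply the boundary $W^{K+2,8}$ estimate for the uniformly elliptic equation \eqref{eq:psi0} on $B_\ell$ and on dyadic half annuli, each rescaled to unit size. Summing the eighth powers, we get
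\begin{equation}\label{eq:psi}
|\psi_0|_{K+2,2}\les S_1 .
\end{equation}
Ordinary elliptic estimates also bound $\psi$ in $W^{K+2,8}$ by $CS_1$ on the support of $\chi_o$.

\subsection{The velocity}
Let $r_0=h(q)$, so that $dq/dt=-r_0^\kp\beta$. The velocity in the flat coordinates is
\[
\hat U=(U^z-dq/dt,\ h'U^z-U^r)=\na^\perp\psi_0+g,
\]
where
\[
g=\big(2\kp\psi-(r^\kp-1)\psi_{0,y}-(r^\kp-r_0^\kp)\beta,\ \ (r^\kp-1)\psi_{0,x}+2\kp h'\psi\big).
\]
Write $\psi=\psi_0+\beta y$. By \eqref{eq:psi}, (R1) and (R2), $|g|_{K+1,9/8}\les S_1$. In particular,
\begin{equation}\label{eq:Uhat}
|\hat U|_{K+1,1}\les S_1 .
\end{equation}

Take a cutoff $\chi_1$ equal to $1$ on $B_{3\delta}$ and supported in $B_{4\delta}$, and set
\[
\mathcal R=-\Delta(\chi_1\psi_0)-\chi\Om .
\]
By \eqref{eq:psi0}, $\mathcal R$ consists of the last three terms of \eqref{eq:psi0} multiplied by $\chi_1$, together with terms supported where $d\asymp1$. Hence \eqref{eq:size}, \eqref{eq:psi}, (R1) and (R2) give $|\mathcal R|_{K,1/8}\les S_1$. By \eqref{eq:ell} and \eqref{eq:scal}, $|u[\mathcal R]|_{K+1,9/8}\les S_1$.

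The function $\chi_1\psi_0$ is the normalized half plane stream function of $\chi\Om+\mathcal R$. Thus $\hat U=u[\chi\Om]+u[\mathcal R]+g$ on $B_{3\delta}$. Take a cutoff $\chi_2$ equal to $1$ on $B_{2\delta}$ and supported in $B_{3\delta}$, and define
\[
e(X)=\lam\ell^{-1}\big(\chi_2(u[\mathcal R]+g)\big)(\ell X).
\]
This field is tangent to the boundary. By \eqref{eq:scal},
\[
\|e\|_{K+1,5/4}\leq\|e\|_{K+1,9/8}\les\lam\ell^{-1/8}S_1=\ell^{1/8}.
\]

\subsection{The source terms}
In the flat coordinates $H_z=r^{-4\kp}(\Theta_x+h'\Theta_y)$. Multiplying the equations for $\Om$ and $\Theta$ by $\chi$ and rescaling, we obtain \eqref{eq:inner} with
\begin{align*}
\cE_1&=(r^{-4\kp}-1)\th_x+r^{-4\kp}h'\th_y+\lam^2\big(\Om\,\hat U\cdot\na\chi-r^{-4\kp}\Theta(\chi_x+h'\chi_y)\big)(\ell X),\\
\cE_2&=\lam^3\ell^{-1}(\Theta\,\hat U\cdot\na\chi)(\ell X).
\end{align*}
By (R1), the coefficients of $\th_x$ and $\th_y$ are $O(\ell^{1/8}\jX^{1/8})$, and so are their derivatives $\jX^j\na^j$. Since $\|\na\th\|_{K,-1/3}\les1$, these two terms contribute $O(\ell^{1/8})$ to $\|\cE\|_K$.

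The other terms are supported where $d\asymp1$. By \eqref{eq:scal}, \eqref{eq:size} and \eqref{eq:Uhat}, they contribute at most a constant times
\[
\lam^2\ell^{-1/4}(S_1^2+S_2)+\lam^3\ell^{-7/12}S_1S_2=2\ell^{1/4}+\ell^{1/3}.
\]

\subsection{The outer region}
We have
\begin{align*}
(\pa_t+U\cdot\na)(\chi_o\Om)&=\chi_oH_z+\Om\,U\cdot\na\chi_o,\\
(\pa_t+U\cdot\na)(\chi_oH)&=4\kp\psi_z\chi_oH+H\,U\cdot\na\chi_o .
\end{align*}
The lifted field $U$ is tangent to $\pa D$. On the support of $\chi_o$, both $U$ and $\psi_z$ are $O(S_1)$ in $W^{K+1,8}$. The standard $W^{K,8}\times W^{K+1,8}$ transport estimate, \eqref{eq:size} and \eqref{eq:S} give
\begin{equation}\label{eq:outer}
\frac{dO}{d\tau}\les\lam(S_2+S_1S_2)\les\ell^{1/3-1/4}=\ell^{1/12}.
\end{equation}
This completes the proof of Lemma~\ref{lem:err}. \qed

\section{Construct the blowup solution}\label{sec:blow}

Take $k=\max(100,n+1)$, and let $\mu$ and $\Pi$ be given by Lemma~\ref{lem:dich}. By density there are $g_1,\dots,g_N\in C_c^\infty$ such that $Ja=\Pi\sum a_ig_i$ is an isomorphism from $\R^N$ onto the range of $\Pi$. We choose four small constants in the order $c,\e,\ell_0,\e'$, with $\ell_0^{1/8}\leq\e^2$. The constants $C$ and $C_1$ in Sections~\ref{sec:data}--\ref{sec:fix} do not depend on them.

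\subsection{The family of data}\label{sec:data}
Choose $W^\flat\in C_c^\infty$ with $\|W^\flat-W^*(0)\|_K\leq\e^2$. Let
\[
\cB=\{\xi=(a,q_0):|a|\leq c\e,\ |q_0|\leq\ell_0^{1/8}/2\},\qquad (\om^a,\th^a)=W^\flat+\sum a_ig_i .
\]
Fix a smooth function $H^\flat>0$ on $\overline D$ that equals $r^{-4\kp}$ on $\cN_{9\delta}$. In the coordinates \eqref{eq:flat} with $q=q_0$, set
\[
\Om_\xi=\ell_0^{-1/3}\om^a(\cdot/\ell_0),\qquad H_\xi=H^\flat+r^{-4\kp}\ell_0^{1/3}\th^a(\cdot/\ell_0).
\]
For small $\ell_0$, the rescaled terms are supported in $B_{\delta/10}$, and $H_\xi$ is uniformly close to $H^\flat$. In particular $H_\xi>0$.

Consider any continuous family of data within $\e'$ of this one in $C^{K+1}$. For each $\xi$, solve \eqref{eq:phys} and follow the boundary particle with $q(0)=q_0$. Put $w=W-W^*$. If $\e'$ is small, then
\begin{equation}\label{eq:init}
\Big\|w(0)-\sum a_ig_i\Big\|_K\leq2\e^2,\qquad O(0)\leq\tfrac12\ell_0^{-1/12},\qquad \|\uu(0)\|_{L^2}\les\ell_0^{-1/12}.
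\end{equation}
In particular $\|w(0)\|_K\leq C(c\e+\e^2)\leq\e/2$. The bound on $\|\uu\|_{L^2}$ persists for $t\leq T\leq1$. Indeed, the energy is conserved if $\kp=1$, and $\frac d{dt}\|\uu\|_{L^2}\les\|H(0)\|_{L^\infty}\les1$ if $\kp=0$.

\subsection{The nonlinear estimate}
Subtracting \eqref{eq:res} from \eqref{eq:inner} gives
\begin{equation}\label{eq:w}
w_\tau=\cL w+F,\qquad F=-v\cdot\na w-e\cdot\na W^*+\cE,
\end{equation}
where $v=u[\om-\om^*]+e$. Define
\[
m(\tau)=\sup_{0\leq s\leq\tau}\max\Big(\e^{-1}e^{\mu s}\|w(s)\|_k,\ \ell(s)^{-1/8}|q(s)|\Big).
\]
Then $m$ is continuous and nondecreasing, and $m(0)\leq1/2$.

\begin{lem}\label{lem:boot}
As long as $m\leq2$, the solution continues, the hypotheses of Lemma~\ref{lem:err} hold, and
\[
\|w\|_K\leq C_1\e e^{-\mu\tau},\qquad \|F\|_k\leq C_1\e^2e^{-2\mu\tau},\qquad |dq/d\tau|\leq C_1\ell^{1/4}.
\]
\end{lem}

\begin{proof}
Assume in addition that $\|w\|_K\leq\sqrt\e$ and $O\leq\ell_0^{-1/12}$, so that Lemma~\ref{lem:err} applies. Note that $\ell^{1/8}\leq\e^2e^{-2\mu\tau}$. By \eqref{eq:ell}, $\|v\|_{K+1,5/4}\les\|w\|_K+\ell^{1/8}$.

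Apply Lemma~\ref{lem:top} at order $K$ with this $v$. By \eqref{eq:Rlin}, \eqref{eq:comm} and \eqref{eq:prod},
\[
|R|_K\les\|w\|_k+\|v\|_{K+1,5/4}\|w\|_K+\|e\|_{K+1,5/4}\|W^*\|_{K+1}+\|\cE\|_K .
\]
Since $\|w\|_K\les[w]_K+\|w\|_k$ and $m\leq2$, we obtain
\[
\frac d{d\tau}[w]_K\leq\Big(-\frac14+C\sqrt\e\Big)[w]_K+C\e e^{-\mu\tau}.
\]
As $\mu<1/10$, this gives $\|w\|_K\leq C\e e^{-\mu\tau}$. Also, \eqref{eq:outer} gives $O\leq O(0)+C\ell_0^{1/12}$. Both extra assumptions are strictly improved, so they persist.

By \eqref{eq:prod}, $\|F\|_k\les\|w\|_K^2+\ell^{1/8}$, which is the bound for $F$. Finally, \eqref{eq:size} bounds $(\Om,H)$ in $W^{K,8}\times W^{K+1,8}$ on bounded intervals of $\tau$. We also have $H\asymp1$, because
\begin{equation}\label{eq:H}
(\pa_t+U\cdot\na)\log H=4\kp\psi_z,\qquad \int\|\psi_z\|_{L^\infty}\,dt\les\int\ell^{1/4}\,d\tau\les1 .
\end{equation}
So $\na\uu$ and $\na H$ are bounded on such intervals, and the solution continues.
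\end{proof}

\subsection{The fixed point argument}\label{sec:fix}
Let $\tau_*(\xi)\in(0,\infty]$ be the first time at which $m=2$. Let $\eta:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
I(\xi)=\int_0^{\tau_*}\eta(m(s))\,\Phi(0,s)\Pi(s)F(s)\,ds
\]
and
\[
\mathcal M(\xi)=\Big(a-J^{-1}\big(\Pi w(0)+I(\xi)\big),\ \ -\int_0^{\tau_*}\eta(m(s))\,\frac{dq}{ds}\,ds\Big).
\]
By \eqref{eq:dich} and Lemma~\ref{lem:boot}, the two integrands are bounded by $C\e^2e^{-\mu s/2}$ and $C\ell(s)^{1/4}$. By \eqref{eq:init}, $\Pi w(0)=Ja+O(\e^2)$. Hence the components of $\mathcal M$ are $O(\e^2)$ and $O(\ell_0^{1/4})$, and $\mathcal M$ maps $\cB$ into itself.

To see that $\mathcal M$ is continuous, extend the integrands by zero for $s\geq\tau_*$ and fix $s$. If $s<\tau_*(\xi)$, they are continuous at $\xi$ by continuous dependence on the data. Suppose that $s\geq\tau_*(\xi)$ and $\xi'\to\xi$. Either $s\geq\tau_*(\xi')$, or
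\[
m(s;\xi')\geq m(\tau_*(\xi);\xi')\to2 .
\]
In both cases the integrands tend to zero. Dominated convergence now shows that $\mathcal M$ is continuous. By Brouwer's theorem it has a fixed point $\xi$.

For this $\xi$ we have $\Pi w(0)=-I(\xi)$. If $m(\tau)\leq1$, then $\eta(m)=1$ on $[0,\tau]$, and Duhamel's formula for \eqref{eq:w} becomes
\begin{multline*}
w(\tau)=\Phi(\tau,0)(I-\Pi)w(0)+\int_0^\tau\Phi(\tau,s)(I-\Pi(s))F(s)\,ds\\
-\int_\tau^{\tau_*}\eta(m(s))\,\Phi(\tau,s)\Pi(s)F(s)\,ds .
\end{multline*}
By \eqref{eq:dich} and Lemma~\ref{lem:boot},
\[
\|w(\tau)\|_k\leq C(c\e+\e^2)e^{-\mu\tau}\leq\tfrac12\e e^{-\mu\tau}.
\]
In the same way,
\[
|q(\tau)|=\Big|\int_\tau^{\tau_*}\eta(m(s))\frac{dq}{ds}\,ds\Big|\leq C\ell^{1/4}\leq\tfrac12\ell^{1/8}.
\]
Thus $m(\tau)\leq1$ implies $m(\tau)\leq1/2$. By continuity, $m\leq1/2$ for all $\tau\geq0$.

\subsection{Proof of Theorem~\ref{thm:main}}
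Take $n'=K+1$ and the datum just constructed. Statement (i) follows from the decay of $\|w\|_k$ and \eqref{eq:sob}.

The upper bounds in (ii) follow from the bounds on $\|W\|_K$ and $O$, and from \eqref{eq:H}. For the lower bounds, recall that $\om^*_x(0)$ and $\th^*_{xx}(0)$ are nonzero constants and that \eqref{eq:point} holds. So $\sup_{B_1}|\om^*|$ and the oscillation of $\th^*$ on $B_1$ are bounded below, uniformly in $\tau$. Now use (i) and $\lam\asymp T-t$. In particular, the solution blows up at time $T$.

For (iii), replace $\chi_o$ by any smooth cutoff that vanishes near $P$. Since $q\to0$, for large $\tau$ we have $d\gtrsim1$ on its support. By \eqref{eq:size} and \eqref{eq:psi}, the estimate \eqref{eq:outer} holds again, with a constant that depends on the cutoff. Its right side is integrable in $\tau$. Hence $\Om$ and $H$ stay bounded in $W^{K,8}$ and $W^{K+1,8}$ away from $P$. The bound for $U$ follows from elliptic regularity and the bound for $\psi$ obtained below.

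For (iv), consider a point at distance $\rho\leq\min(\ell_0,\delta/2)$ from the origin of the flat coordinates, at time $\tau$. Let $A$ be a large constant, and define $\tau_\rho$ by $\ell(\tau_\rho)=\rho/A$. We claim that at this point
\begin{equation}\label{eq:far}
|\Om|\les\lam(\tau_\rho)^{-1},\qquad |\na\Theta|\les\lam(\tau_\rho)^{-2}.
\end{equation}
For $\tau\leq\tau_\rho$ this follows from the bound on $\|W\|_K$. For $\tau>\tau_\rho$, follow the particle through this point back to time $\tau_\rho$. By \eqref{eq:Uhat} and \eqref{eq:sob}, $|\hat U|/d+|\na\hat U|\les S_1d^{-1/4}$. As long as the distance of the particle from the origin lies in $[\rho/2,2\rho]$,
\[
\int\Big(\frac{|\hat U|}\rho+|\na\hat U|\Big)dt\les\int_{\tau_\rho}^\infty\Big(\frac\ell\rho\Big)^{1/4}d\tau\les A^{-1/4}.
\]
So the distance stays in this range, and $|\na\Theta|$ changes along the trajectory by a factor of at most $2$. This gives the second bound in \eqref{eq:far}. The first follows by integrating the equation for $\Om$ over a time interval of length $O(\lam(\tau_\rho))$.

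By the definition of $\gamma$, $\lam(\tau_\rho)=\rho^{1/\gamma+o(1)}$ as $\rho\to0$. Thus $\Om$ stays bounded in $L^s$ for $s<2\gamma$, and $\na H$ stays bounded in $L^s$ for $s<\gamma$. By \eqref{eq:glob}, $\psi$ stays bounded in $W^{2,s}$ for $s<2\gamma$. Morrey's inequality in the two variables $(r,z)$ near $P$ now gives the upper bounds in (iv). On the other hand, by (i) the oscillation of $\Theta$ on $B_\ell$ is at least a constant times
\[
\ell\lam^{-2}=\ell^{1-2/\gamma+o(1)} .
\]
Hence $H$ is unbounded in $C^\alpha$ for $\alpha>1-2/\gamma$. \qed

\subsection{Proof of Theorems~\ref{thm:B} and \ref{thm:E}}
Let $\kp=1$ and $G_\xi=\sqrt{H_\xi}$. By the Weierstrass theorem and averaging over the rotations of $\R^4$, polynomials in $(r^2,z)$ are dense in $C^{n'}(\overline D)$ among the smooth functions of $(r,z)$. In the periodic cylinder we use trigonometric polynomials in $z$.

Approximate $(\Om_\xi,G_\xi)$ at finitely many points $\xi$, and interpolate with a partition of unity on $\cB$. This gives a continuous family of polynomials $(\Om'_\xi,G'_\xi)$ with $G'_\xi>0$, such that $(\Om'_\xi,G_\xi'^2)$ is within $\e'$ of $(\Om_\xi,H_\xi)$. By Theorem~\ref{thm:main}, one member $(\Om',G')$ of this family blows up. Its vorticity
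\[
\vom=\Om'(-x_2,x_1,0)+(-x_1G'_z,\ -x_2G'_z,\ 2G'+rG'_r)
\]
is a polynomial vector field. The rates and the H\"older bounds in Theorem~\ref{thm:E} follow from (ii)--(iv), since $\om^\vartheta=r\Om$ and $u^\vartheta=r\sqrt H$ with $H\asymp1$.

Now let $\cD$ be the unit ball. On the polynomials in $(r^2,z)$ of degree at most $j$, the linear map
\[
p\mapsto\Delta_{\R^5}\big((1-r^2-z^2)p\big)
\]
is injective by the maximum principle, and hence onto. So the initial stream function $\psi$ is a polynomial, and so is the initial velocity
\[
\uu=(-x_1\psi_z-x_2G',\ -x_2\psi_z+x_1G',\ 2\psi+r\psi_r).
\]
For $\kp=0$, approximate $(\Om_\xi,H_\xi)$ directly by polynomials and argue in the same way. \qed

\appendix

\section{Weighted inequalities}\label{app:ineq}

Cover $\R^2_+$ by $B_1$ and dyadic half annuli, and rescale each piece to unit size. Apply the usual Sobolev, product, Gagliardo--Nirenberg and boundary elliptic estimates on each piece, and sum the eighth powers. For $n\geq2$ and $0\leq j\leq n$ this gives
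\begin{align}
|\na^jf|&\les\jX^{\sigma-j-1/4}\|f\|_{j+1,\sigma},\label{eq:sob}\\
\|fg\|_{n,\sigma+\sigma'-1/4}&\les\|f\|_{n,\sigma}\|g\|_{n,\sigma'},\label{eq:prod}\\
\|\jX^{n-\sigma}(\na^n(v\cdot\na g)-v\cdot\na\na^ng)\|&\les\|v\|_{n,5/4}\|g\|_{n,\sigma},\label{eq:comm}\\
\|f\|_{n-1,\sigma}&\leq\epsilon\|\jX^{n-\sigma}\na^nf\|+C_\epsilon\|f\|_{0,\sigma},\label{eq:int}\\
\|\jX^{n+\sigma}\na^jf\,\na^{n-j}g\|&\les\|f\|_{L^\infty}\|g\|_{n,-\sigma}+\|\jX^\sigma g\|_{L^\infty}\|f\|_{n,0}.\label{eq:moser}
\end{align}
If $\phi(x,0)=0$, the same argument gives
\begin{equation}\label{eq:elltop}
\|\jX^n\na^{n+2}\phi\|\leq C_n\big(\|\jX^n\na^n\Delta\phi\|+\|\phi\|_{n+1,2}\big).
\end{equation}

Finally, for $\sigma\in\{0,1/8\}$ and $n\geq0$, the normalized stream function $\phi$ of $\om$ satisfies
\begin{equation}\label{eq:ell}
\|u[\om]\|_{n+1,\sigma+1}\les\|\phi\|_{n+2,\sigma+2}\les\|\om\|_{n,\sigma}.
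\end{equation}
To prove this, extend $\om$ oddly in $y$. The weight $\jX^{-8\sigma}$ belongs to the Muckenhoupt class $A_8$, so $\|\jX^{-\sigma}\na^2\phi\|\les\|\jX^{-\sigma}\om\|$ by \cite[Chapter V]{St}. Since $\phi(0)=0$, $\na\phi(0)=0$ and $8>2$, Hardy's inequality gives $\|\phi\|_{2,\sigma+2}\les\|\jX^{-\sigma}\na^2\phi\|$. The higher derivatives are bounded by the local elliptic estimates on the dyadic pieces.

\section{The outgoing property of the solution}\label{app:out}

In this appendix we prove Lemma~\ref{lem:out}. We use polar coordinates $(\rho,\beta)$ in the first quadrant.

\subsection{The radial velocity}
We isolate the leading mode of the Biot--Savart law, as in \cite{KS,E}. If $f=\sum_{j\geq1}f_j(\rho)\sin2j\beta$, its stream function is
\begin{equation}\label{eq:fourier}
\phi=\sum_{j\geq1}\frac{\sin2j\beta}{4j}\int_0^\infty\min\Big(\frac\rho{\rho'},\frac{\rho'}\rho\Big)^{2j}f_j(\rho')\,\rho'\,d\rho' ,
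\end{equation}
and $X\cdot u[f]=-\pa_\beta\phi$. The part with $j=1$ and $\rho'>\rho$ contributes $-s(\rho)\cos2\beta$ to $X\cdot u[f]/|X|^2$, where
\[
s(\rho)=\frac12\int_\rho^\infty f_1(\rho')\frac{d\rho'}{\rho'},\qquad |f_1(\rho')|\leq\frac4\pi\sup_{|Y|=\rho'}|f(Y)| .
\]
Since $\sum f_j^2\leq2\|f\|_{L^\infty}^2$, the Cauchy--Schwarz inequality bounds the remaining part by
\[
\frac{\|f\|_{L^\infty}}{\sqrt2}\int_0^1\frac{t^3+t}{\sqrt{1-t^4}}\,dt=\frac{\|f\|_{L^\infty}}{\sqrt2}\Big(\frac12+\frac\pi4\Big)\leq\|f\|_{L^\infty}.
\]

Take $f=\om-\bar\om$. By Proposition~\ref{prop:CH}(c), the total variation of $s$ is at most
\[
\frac2\pi\int_0^\infty\min(10^{-3},10^{400}\rho,\rho^{-1/16})\frac{d\rho}\rho=\frac2\pi\,10^{-3}(17+451\log10)<0.673 .
\]
Moreover $s(\infty)=0$, and $|s(0)|=|\pa_x(u_1-\bar u_1)(0)|<5\cdot10^{-4}$. Hence $|s|<0.337$ everywhere. Together with Proposition~\ref{prop:CH}(b), this gives
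\[
X\cdot V\geq(0.4-0.337-0.001)|X|^2\geq|X|^2/20 .
\]

\subsection{Decay and compactness}
By \eqref{eq:fourier} with $f=\om$ and Proposition~\ref{prop:CH}(d), $|\phi|\les\jX^{2-1/16}$. Rescale the half annulus $|X|\asymp\rho\geq1$ to unit size. There $\om$ is $O(\rho^{-1/16})$ in $L^\infty$ and $O(\rho^{3/2})$ in $C^{1/2}$. By interpolation it is $O(\rho^{-1/32})$ in $C^{1/100}$. The Schauder estimate, applied on these annuli and on $B_2$, shows that $|\na u|\les\jX^{-1/32}$ and that $\na u$ is locally H\"older continuous, uniformly in $\tau$.

Along the characteristics of $V$, the logarithmic growth rate of $\jX^{2/3}|\na\th|$ is at most
\[
2c_\om+|\na u|+\tfrac23X\cdot V/\jX^2 .
\]
By \eqref{eq:range} this is negative for large $|X|$. Since $\na\th$ is bounded and the data have compact support, we get $|\na\th|\les\jX^{-2/3}$. The compactness statement now follows from Proposition~\ref{prop:CH}(d) and the Arzel\`a--Ascoli theorem.

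Since $\th(0)=0$, we also have $|\th|\les\jX^{1/3}$. Therefore $\|\jX^{-2/3}\th\|$ and $\|\th_x\|$ are bounded. Finally,
\[
\frac d{d\tau}\|\om\|\leq\Big(c_\om+\frac{c_l}4\Big)\|\om\|+\|\th_x\|\leq-0.26\|\om\|+C .
\]
Hence $|W|_*$ is bounded. \qed

\end{document}
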